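\documentclass[10pt]{amsart}
\usepackage[letterpaper,textwidth=15cm,textheight=22cm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\newcommand{\Shv}{\mathsf{Shv}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Perv}{\mathsf{Perv}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Sch}{\mathsf{Sch}}
\newcommand{\gr}{\mathsf{gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\tIC}{\widetilde{\mathrm{IC}}}
\newcommand{\Dc}{D_{\mathrm{cons}}}
\DeclareMathOperator{\oblv}{\mathsf{oblv}}
\DeclareMathOperator{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
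\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\DD}{\mathbb D}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aone}{\mathbb A^1}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Sd}{\mathfrak S_d}
\newcommand{\tw}[1]{\langle #1\rangle}

\title{Mixed geometry for all constructible sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a graded lift of the entire category of constructible $\overline{\mathbb Q}_\ell$-sheaves on any Artin stack of finite type with affine stabilizers, over any algebraically closed field in which $\ell$ is invertible. It has the six operations, a perverse $t$-structure and a transversal weight structure, and every simple perverse sheaf lifts to a pure object. We also prove that such a theory is unique up to equivalence.

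Ho and Li constructed graded sheaves over $\overline{\FF}_q$, lifting the subcategory generated by mixed sheaves. Their category is a full subcategory of ours. To treat a sheaf that no Frobenius fixes, we let Frobenius act on the coefficients as well, and import the weights from the periodic points of an orbit closure.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A graded lift, or mixed version, of a category of sheaves \cite{BGS} turns weights into a grading on morphisms. Such gradings lie behind formality and Koszul duality in representation theory. They were first built by hand, and later from mixed Tate motives \cite{SW,ES}, on spaces with special stratifications. Ho and Li \cite{HL} removed the restriction on the space. For a stack $\cY$ over $\overline{\FF}_q$ with a form $\cY_0$ over $\FF_q$, they start from mixed sheaves and set
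\[
\Shv^{\mathrm{HL}}_{\gr,c}(\cY)=\Shv_{\mathsf m,c}(\cY_0)\otimes_{\Shv_{\mathsf m,c}(\Spec\FF_q)}\Vect^{\gr,c}.
\]
Their main theorem gives this category the six operations and transversal weight and $t$-structures, and shows that it is a graded lift.

Two restrictions remain. The ground field must be $\overline{\FF}_q$. Moreover, what is lifted is only the subcategory $\Shv_{\infty,c}(\cY)\subset\Shv_c(\cY)$ generated by mixed sheaves. This subcategory is small: among the tame rank one local systems on $\Gm$, it contains only those of finite order. We remove both restrictions, and show that the resulting theory is unique.

\begin{rmk}
Gaitsgory, Lin and Reeves \cite{GLR} refine the grading of Ho and Li, again for sheaves of arithmetic origin. Li \cite{Li} transfers it to certain categories of sheaves over $\mathbb C$. Over $\mathbb C$ one also has mixed Hodge modules, now available on stacks \cite{Tu}, and mixed twistor modules \cite{Mo}. The latter reach all semisimple perverse sheaves, and Ho and Li suggest building graded sheaves from them. We know of no earlier graded lift of all constructible sheaves with the six operations.
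\end{rmk}

\subsection{A sketch of the construction}
An irreducible local system $L$ is a point $z$ of a deformation space on which automorphisms of the ground field act. Let $\Spec R$ be the closure of its orbit. A multiple of $L$ extends to an equivariant family over $R$, whose cohomology groups are generically equivariant vector bundles. Such bundles form a Tannakian category. The periodic points of Frobenius are dense in $\Spec R$, and the fibres there are graded by weights. By comparing fibre functors, we move this grading to the fibre at $z$. We then form the tensor product of Ho and Li, with equivariant families in place of mixed sheaves.

The idea of reaching periodic points through de Jong's conjecture \cite{dJ} is Drinfeld's \cite{Dr}, who worked over $\mathbb C$. The density we need is of the kind conjectured by Esnault and Kerz \cite{EK}. We prove it in the required form, with the help of a weight argument that goes back to Litt \cite{Lit}. Gaitsgory's proof of de Jong's conjecture \cite{G2} assumes $\ell>2$, so we include an argument valid for every $\ell$.

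\subsection{Conventions}
Fix an algebraically closed field $k$ and a prime $\ell$ invertible in $k$. Put $\Lambda=\overline{\mathbb Q}_\ell$. Schemes over $k$ are separated and of finite type. As in \cite{HL}, stacks are Artin stacks of finite type with affine stabilizers. We write $\Shv_c$ for bounded constructible $\Lambda$-complexes, $\Vect^{\gr}$ for $\ZZ$-graded complexes, and $V\tw n_m=V_{m+n}$. \emph{Degree} refers to this extra grading. A superscript $c$ denotes compact objects. Categories of complexes are stable $\infty$-categories, and tensor products of small ones are idempotent completed.

For a module $\cC$ over a rigid tensor category $\cA$, the enriched Hom is denoted $\uHom$. For a tensor functor $\phi\colon\cA\to\cA'$ of rigid categories and $F,G\in\cC$, we have in $\cC\otimes_{\cA}\cA'$ \cite[\S A.5]{HL}
\begin{equation}\label{eq:ind}
\uHom(F\boxtimes\one,G\boxtimes\one)\simeq\phi\,\uHom(F,G).
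\end{equation}

\subsection{The main results}

\begin{defn}\label{def:theory}
A \emph{graded sheaf theory} is a functor $\cD$ from $\Sch_k^{\mathrm{op}}$ to small idempotent complete symmetric monoidal $\Vect^{\gr,c}$-linear categories, with an equivalence of symmetric monoidal categories
$\cD(X)\otimes_{\Vect^{\gr,c}}\Vect^c\simeq\Shv_c(X)$, natural for pullback. We write $\oblv\colon\cD\to\Shv_c$ for the induced functor.
\end{defn}

Such a theory automatically has the six operations and Verdier duality $\DD$, extends to stacks, and satisfies $\cD(\pt)=\Vect^{\gr,c}$ (\S\ref{ss:formal}). We say that $F$ has \emph{weights $\le n$} if $H^i(F_x)$ lies in degrees $\le n+i$ for all $i$ and all $k$-points $x$. It has \emph{weights $\ge n$} if $\DD F$ has weights $\le-n$, and is \emph{pure of weight $n$} if both hold. The theory is \emph{mixed} if, on schemes:
\begin{enumerate}[label=(M\arabic*)]
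\item $H^2_c(\Aone,\one)$ lies in degree $2$;
\item the functors $f_!$ preserve weights $\le n$;
\item every simple perverse sheaf is the image of a pure object.
\end{enumerate}

\begin{thm}\label{thm:main}
There is a mixed graded sheaf theory $\Shv_{\gr,c}$ over $k$. On stacks it has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The functor $\oblv$ induces $\Shv_{\gr,c}(\cY)\otimes_{\Vect^{\gr,c}}\Vect^c\simeq\Shv_c(\cY)$.
\item The categories $\Ind\Shv_{\gr,c}(\cY)$ carry $f^*$, $f_*$, $f^!$, $\otimes$, and also $f_!$ whenever the usual $f_!$ preserves constructibility. Constructible objects have internal Homs and Verdier duals. These operations commute with $\oblv$, and $f_!$ satisfies base change and the projection formula.
\item The weights define a bounded weight structure on $\Shv_{\gr,c}(\cY)$. It is transversal to a perverse $t$-structure for which $\oblv$ is $t$-exact. For each $n$, $\oblv$ is an equivalence from the pure perverse objects of weight $n$ to all semisimple perverse sheaves on $\cY$.
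\item The functors $f^*,f_!$ preserve weights $\le n$, and $f^!,f_*$ preserve weights $\ge n$, whenever they preserve constructibility.
\item $\Shv_{\gr,c}(\cY)$ is a mixed version of $\Shv_c(\cY)$ in the sense of \cite[Def.~4.2]{Ri}. Its perverse heart is a grading on $\Perv_c(\cY)$ in the sense of \cite[Def.~4.3.1]{BGS}.
\end{enumerate}
\end{thm}

The construction makes many choices, but the outcome does not depend on them.

\begin{thm}\label{thm:unique}
Any two mixed graded sheaf theories over $k$ are equivalent as functors to symmetric monoidal $\Vect^{\gr,c}$-linear categories, by an equivalence that matches the pure lifts of weight $n$ of each simple perverse sheaf.
\end{thm}

\begin{prop}\label{prop:compare}
If $k=\overline{\FF}_q$, then $\Shv^{\mathrm{HL}}_{\gr,c}(\cY)$ is the full subcategory $\oblv^{-1}\Shv_{\infty,c}(\cY)$ of $\Shv_{\gr,c}(\cY)$, with the induced weights and $t$-structure.
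\end{prop}

\begin{rmk}
We do not claim that the equivalence in Theorem~\ref{thm:unique} is canonical, or that it commutes with $\oblv$. The hypothesis on stabilizers cannot be dropped from Theorem~\ref{thm:main}(iii), by Drinfeld's example in \cite{Su}. Indeed, for an elliptic curve $C$, the group $H^2(BC)\simeq H^1(C)$ lies in degree $1$. This gives a nonzero map $\one\to\one\tw1[2]$ from weight $0$ to weight $1$.
\end{rmk}

\subsection{Outline}
In \S\ref{s:arith} we study orbit closures and their periodic points. In \S\ref{s:constr} we construct a mixed theory on schemes, and in \S\ref{s:weights} we deduce Theorem~\ref{thm:main}. Theorem~\ref{thm:unique} and Proposition~\ref{prop:compare} are proved in \S\ref{s:unique}. Appendix~\ref{s:dJ} treats de Jong's conjecture.

\section{Orbit closures and their arithmetic points}\label{s:arith}
This section supplies the arithmetic input. In \S\ref{ss:frob} we relate $k$ to finite fields, and in \S\ref{ss:periodic} we give a criterion for the density of periodic points. In \S\ref{ss:coeff} we place every irreducible local system in a family to which the criterion applies.

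\subsection{Frobenius elements}\label{ss:frob}
The letters $k_0,k_1$ denote finitely generated subfields of $k$. We regard $\Gamma_{k_0}=\operatorname{Aut}(k/k_0)$ as a discrete group.

A \emph{Frobenius element} is an automorphism $\gamma$ of $k$ together with a $\gamma$-stable valuation ring $V$ of $k$, such that the residue field $\kappa$ is $\overline{\FF}_q$ with $\ell\nmid q$, and $\gamma$ acts on $\kappa$ by $a\mapsto a^{1/q}$. A statement holds for \emph{almost all $\gamma$} if there is a finitely generated subring $B\subset k$ such that it holds whenever $B\subset V^\gamma$.

This condition passes to positive powers of $\gamma$, and it can always be met. Indeed, parameters at a regular closed point of $\Spec B[1/\ell]$ and a transcendence basis of $k$ over $B$ define a lexicographic valuation with finite residue field. Extend it to $k$ and take $\gamma$ in the decomposition group.

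Let $U$ be a smooth connected pointed scheme. An \emph{$\ell$-adic quotient} of $\pi_1(U)$ is a group
$\Pi=\pi_1(U)/\ker(N\to N^{(\ell)})$,
where $N$ is an open normal subgroup and $N^{(\ell)}$ is its maximal pro-$\ell$ quotient. Such a $\Pi$ is topologically finitely generated, and every local system comes from one. The group $\Gamma_{k_0}$ acts on $\Pi$ for large $k_0$, and each finite quotient of $\Pi$ is fixed by some $\Gamma_{k_1}$.

\begin{lem}\label{lem:sp}
Let $U\subset X$ be smooth, connected and locally closed. Fix $\Pi$ and $x\in X(k)$. For almost all $\gamma$, these data have a reduction defined over $\FF_q$, the group $\Pi$ is a quotient of $\pi_1(U_\kappa)$, and for every continuous $\Lambda$-representation $L$ of $\Pi$,
\[
H^*_c(U,L)\simeq H^*_c(U_\kappa,L_\kappa),\qquad \IC(L)_x\simeq\IC(L_\kappa)_{x_\kappa}.
\]
These identifications are natural in $L$ and compatible with $\gamma$.
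\end{lem}
\begin{proof}
This is the argument of \cite[\S6.1]{BBD}; we recall why it is uniform in $L$. Let $U'\to U$ be the cover defined by $N$. By \cite[2.2.10]{BBD}, choose a stratification of $X$ adapted to $U$ and $x$, and a finite list of simple $\FF_\ell$-local systems on each stratum, as follows. The complexes built from listed sheaves are stable under direct image between unions of strata, and they include $(U'\to U)_*\FF_\ell$.

Spread these data out over a ring $B$. By generic base change \cite[Th.~finitude]{D1}, we may assume that the finitely many direct images involved commute with base change and are built from listed sheaves. We may also assume that the direct images to $\Spec B$, with and without supports, of the listed sheaves and of $\FF_{\ell,U'}$ are lisse and commute with base change.

Suppose $B\subset V^\gamma$, and let $S$ be the strict localization of $\Spec B$ at $\kappa$. The maps $U'\to U'_S\leftarrow U'_\kappa$ are isomorphisms on $\FF_\ell$-cohomology, hence on pro-$\ell$ fundamental groups. So $\Pi$ is a quotient of the fundamental group of each of $U,U_S,U_\kappa$, and $L$ extends to $U_S$. The reduction of a lattice in $L$ is built from listed sheaves, because $N^{(\ell)}$ acts trivially on simple $\FF_\ell[\Pi]$-modules. Form the direct image with supports, and Deligne's formula $\tau_{\le}j_*\cdots\tau_{\le}j_*$ for $\IC$, over $S$. They commute with base change, and are lisse on $S$ and along the strata respectively. Lisse sheaves on $S$ are constant, which gives the isomorphisms.
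\end{proof}

We use the following facts about a smooth variety $U$ of dimension $d$ over a finite field.
\begin{enumerate}[label=(F\arabic*)]
\item A geometrically irreducible lisse Weil sheaf becomes pure of weight $0$ after a constant twist \cite[\S1.3]{D2}, \cite[VII.7]{La}, \cite{D3}.
\item If $L$ is lisse and pure of weight $0$, its geometric cohomology $H^i$ has weights $\ge i$, and $H^i(\IC(L)_x)$ has weights $\le d+i$ \cite[3.3.5]{D2}, \cite[5.3.2]{BBD}.
\item If moreover $d=1$, the weights of $H^i_c$ are integers in $[-\operatorname{rk}L,\,i]$, and $H^2_c$ is pure of weight $2$ \cite[1.8.4, 3.2.3]{D2}.
\end{enumerate}

\subsection{Periodic points}\label{ss:periodic}
For an automorphism $\gamma$ of a ring $R$, put $R_\gamma=R/(\gamma a-a: a\in R)$. The blow-up argument below is the one behind McAdam's theorem on asymptotic primes \cite{Mc}.

\begin{lem}\label{lem:dense}
Let $(R,\fm)$ be a complete Noetherian local domain of characteristic $0$, with finite residue field of characteristic $\ell$. Let $\gamma$ be an automorphism. Suppose that for all $n\ge1$ the ring $R_{\gamma^n}$ is finite over $\ZZ_\ell$ and $R_{\gamma^n}[1/\ell]$ is reduced. Then $\bigcup_n\Spec R_{\gamma^n}[1/\ell]$ is dense in $\Spec R$.
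\end{lem}
\begin{proof}
Choose a finite inclusion $R_0=\ZZ_\ell[[t_1,\dots,t_d]]\subset R$. It is generically \'etale. So there is $\sum a_i\otimes b_i\in R\otimes_{R_0}R$ that kills the ideal of the diagonal and has $e=\sum a_ib_i\ne0$. Put
\[
I_n=(\gamma^na-a:a\in R),\qquad J_n=(\gamma^nt_j-t_j:1\le j\le d),\qquad e_n=\textstyle\sum a_i\gamma^n(b_i).
\]
The maps $\mathrm{id},\gamma^n\colon R\to R/J_n$ agree on $R_0$, so they define a map from $R\otimes_{R_0}R$. Hence $e_nI_n\subset J_n$.

Suppose that $h\neq0$ vanishes on the union. By reducedness, $h$ is $\ell$-power torsion in the finite $\ZZ_\ell$-module $R/I_n$. Thus $\fm^ch\subset I_n$ for some $c=c(n)$, and so $\fm^che_n\subset J_n$.

Fix a discrete valuation $v$ dominating $R$. We claim that $v(he_n)\ge v(J_n)$. This is clear if $J_n=0$. Otherwise let $Y$ be the normalized blow-up of $J_n$. It is finite over a closed subscheme of $\mathbb P^{d-1}_R$, and $\dim R=d+1$. By the dimension formula, the closed fibre of $Y$ has codimension at least $2$. Away from that fibre, $he_n$ is a section of the line bundle $J_n\cO_Y$. By normality it is a section everywhere. Since $v$ has a centre on $Y$, the claim follows.

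Given $m$, choose $n$ so that $\gamma^n$ is trivial on the finite ring $R/\fm^m$. Then $v(J_n)\ge m$ and $v(e_n-e)\ge m$, so $v(he)\ge m$. As $m$ is arbitrary, $he=0$, a contradiction.
\end{proof}

\subsection{Coefficient rings}\label{ss:coeff}

\begin{defn}
A \emph{coefficient ring} consists of a field $k_0$, a finite extension $E\subset\Lambda$ of $\mathbb Q_\ell$, a complete Noetherian local $\cO_E$-algebra $R$ with an action of $\Gamma_{k_0}$, and an augmentation $z\colon R\to\cO_E$, such that:
\begin{enumerate}[label=(C\arabic*)]
\item for every $n$, some $\Gamma_{k_1}$ acts trivially on $R/\fm^n$;
\item for every $k_1\supset k_0$, the ideal $\mathfrak a_{k_1}=\bigcap_{\gamma\in\Gamma_{k_1}}\ker(z\circ\gamma)$ is zero;
\item for almost all $\gamma$, the ring $R_\gamma$ is finite over $\ZZ_\ell$ and $R_\gamma[1/\ell]$ is reduced.
\end{enumerate}
\end{defn}

Conditions (C1) and (C2) make $R$ a domain of characteristic $0$. Indeed, some $\Gamma_{k_1}$ fixes all minimal primes by (C1), so a minimal prime inside $\ker z$ vanishes by (C2). If only (C1) holds, the ideals $\mathfrak a_{k_1}$ increase with $k_1$ and stabilize. The quotient by the stable ideal is the \emph{orbit closure} of $z$. It satisfies (C1) and (C2) over a larger $k_0$, and it inherits (C3) from $R$.

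A morphism of coefficient rings enlarges $k_0$ and $E$ and gives an equivariant $\cO_E$-algebra map compatible with $z$. By (C2) it is unique and injective. Any two coefficient rings map to a third: extend scalars, form the completed tensor product, and take the orbit closure.

Let $\mathcal W$ be the directed set of pairs $(R,W)$, where $W$ is a nonempty $\Gamma_{k_0}$-stable open subset of $\Spec R[1/\ell]$. Here $(R',W')\ge(R,W)$ if there is a morphism $R\to R'$ under which $W'$ maps to $W$. By (C2), every such $W$ contains $z$. We write $W(\Lambda)$ for the $\cO_E$-linear $\Lambda$-points of $W$ whose image is finite over $\cO_E$.

\begin{lem}\label{lem:radical}
Let $U_0$ be a smooth geometrically connected variety over $\FF_q$ with a rational base point, and let $\pi$ be its geometric fundamental group. Let $C$ be a finite-dimensional $\Lambda$-algebra with a Frobenius automorphism, spanned by the image of a continuous equivariant homomorphism $\pi\to C^\times$. Let $\fr$ be its radical. Then the Weil sheaf $\bar C=C/\fr$, with $\pi$ acting by left multiplication, is pure of weight $0$, and $\fr$ has negative weights.
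\end{lem}
\begin{proof}
A power of Frobenius preserves each factor $\operatorname{End}(V)$ of $\bar C$ and acts on it by conjugation. So $V$ is a Weil sheaf, which we may take pure of weight $0$ by (F1). The factor is the tensor product of $V$ with the dual of its stalk at the base point, so it is pure of weight $0$.

Every $\pi$-map $C/\fr^2\to\bar C$ kills $\fr$. Hence the boundary map
\[
\Hom_\pi(\fr/\fr^2,\bar C)\to H^1(U_{0,\overline{\FF}_q},\mathcal End\,\bar C)
\]
is injective. Its target has weights $\ge1$ by (F2). The trace form of $\bar C$ identifies its source with $(\fr/\fr^2)^\vee$. Finally, $\fr^i/\fr^{i+1}$ is a quotient of $(\fr/\fr^2)^{\otimes i}$.
\end{proof}

\begin{prop}\label{prop:family}
Let $L$ be an irreducible local system of rank $r$ on a smooth connected scheme $U$. There are an $\ell$-adic quotient $\Pi$, a pair $(R,W)\in\mathcal W$, and a finite $R$-module $A$ with a continuous $R$-linear action of $\Pi$ and a compatible semilinear action of $\Gamma_{k_0}$, such that:
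\begin{enumerate}[label=\textup{(\roman*)}]
\item $A$ is locally free on $W$, and $A_z\simeq L^{\oplus r}$;
\item for almost all $\gamma$ and all $\gamma$-fixed $y\in W(\Lambda)$, the sheaf $A_y$ on the reduction of $U$ is pure of weight $0$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $L$ as $\rho\colon\Pi\to\GL_r(\cO_E)$. We use Chenevier's determinants \cite{Ch}. The determinant of the reduction of $\rho$ has a universal deformation ring. This ring is complete, local and Noetherian, and is topologically generated by coefficients of characteristic polynomials. It satisfies (C1), since the universal determinant modulo $\fm^n$ factors through a finite quotient of $\Pi$. Let $R$ be the orbit closure of the point $z$ given by $\rho$. Let $T\colon\Pi\to R$ be the trace and $K$ the fraction field.

Over an algebraically closed field, a determinant comes from a semisimple representation \cite[Thm.~A]{Ch}. That representation is irreducible exactly when some Gram determinant $\det(T(g_ig_j))_{i,j\le r^2}$ is nonzero. Let $W\subset\Spec R[1/\ell]$ be this locus. It contains $z$, hence the generic point. Let $A\subset M_r(\overline K)$ be the $R$-span of $\Pi$.

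The determinant factors through $A$. Also, $A$ is the quotient of $R[\Pi]$ by the kernel of the trace form, so $\Gamma_{k_0}$ acts on it. The map $a\mapsto(T(ag_i))_i$ embeds $A$ in $R^{r^2}$. So $A$ is finite over $R$, and left multiplication by $\Pi$ is continuous. Where a Gram determinant is invertible, the $g_i$ form a basis of $A$ and the fibres are matrix algebras. This proves (i), and (ii) follows from Lemmas~\ref{lem:sp} and~\ref{lem:radical}. It remains to check (C3) for $\gamma$ as in Lemma~\ref{lem:sp}.

Suppose that $R_\gamma$ is not finite over $\ZZ_\ell$. Then $R_\gamma/\ell$ has positive dimension, so there is a continuous map $R_\gamma\to\FF[[t]]$ with infinite image, for some finite field $\FF$. The arithmetic fundamental group of the reduction of $U$ acts on the torsion-free quotient of $A\otimes_R\FF[[t]]$. By Theorem~\ref{thm:dJ}, $\Pi$ has finite image in $A\otimes_R\FF((t))$. The roots of the characteristic polynomials are then roots of unity, so their coefficients map into $\FF$. Thus $R$ maps into $\FF$, a contradiction.

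The finite $E$-algebra $R_\gamma[1/\ell]$ is generated by the values of $T$. To see that it is reduced, take an $E$-algebra map to $\Lambda[\varepsilon]/\varepsilon^2$. We must show that $T(\Pi)$ lands in $\Lambda$. Let $C$ be the $\Lambda$-span of $\Pi$ in $A\otimes_R\Lambda[\varepsilon]/\varepsilon^2$. The map $T$ is $\gamma$-invariant on $C$, so it kills the radical by Lemma~\ref{lem:radical}. A trace on a product of matrix algebras is determined by its values on idempotents. By the pseudocharacter identity, these values are roots of $t(t-1)\cdots(t-r)$. They therefore lie in $\Lambda$.
\end{proof}

\section{Graded sheaves: construction and functoriality}\label{s:constr}
We first show in \S\ref{ss:formal} that the functoriality of a graded theory is automatic. Equivariant families of sheaves are introduced in \S\ref{ss:equiv}, and graded over a point in \S\ref{ss:point}. The resulting theory (\S\ref{ss:constr}) is graded by a very large group, which we cut down to $\ZZ$ in \S\ref{ss:integral}.

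\subsection{Formal properties}\label{ss:formal}
Let $\Omega\supset\ZZ$ be an abelian group. We define $\Omega$-graded sheaf theories as in Definition~\ref{def:theory}, using $\Omega$-graded complexes $\Vect^\Omega$.

For a presentable $\Vect^\Omega$-module $\cC$, put $\bar\cC=\cC\otimes_{\Vect^\Omega}\Vect$. The functor $\oblv\colon\cC\to\bar\cC$ has a continuous right adjoint $\mathsf c$, natural in $\cC$, with $\mathsf c\oblv F=\bigoplus_aF\tw a$. Thus $F$ is a natural retract of $\mathsf c\oblv F$. It follows that $\oblv$ is conservative, that it preserves and reflects compactness, and that for compact $F$
\begin{equation}\label{eq:hom}
\Hom(\oblv F,\oblv G)=\bigoplus_{a\in\Omega}\Hom(F,G\tw a).
\end{equation}

\begin{lem}\label{lem:adjoint}
Let $\phi$ be a continuous $\Vect^\Omega$-linear functor. If $\bar\phi$ has a left adjoint, or a continuous right adjoint, then so does $\phi$, and the adjoints commute with $\oblv$. If $\bar\phi$ is an equivalence, so is $\phi$.
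\end{lem}
\begin{proof}
If $\bar\phi$ preserves products, so does $\phi\mathsf c=\mathsf c\bar\phi$, and hence so does $\phi$, by passing to retracts. If $\bar\phi^R$ is continuous, so is $\phi^R\mathsf c\oblv=\mathsf c\bar\phi^R\oblv$, and hence so is its retract $\phi^R$. In both cases the adjoint is linear, because $\Vect^\Omega$ is rigid \cite[\S A.4]{HL}. So it induces the adjoint of $\bar\phi$. The last claim follows by conservativity.
\end{proof}

\subsubsection{The six operations}\label{sss:six}
We use two results of Liu and Zheng \cite{LZ}; see also \cite[\S\S3.3--3.4]{HeM}. Consider a functor from $\Sch_k^{\mathrm{op}}$ to presentably symmetric monoidal categories. Suppose that pullback has a left adjoint for open immersions and a continuous right adjoint for proper maps, and that the resulting base change, projection and exchange maps are invertible. Then the functor extends to a six-functor formalism. If moreover smooth maps satisfy Poincar\'e duality and smooth covers satisfy descent, the formalism extends uniquely to stacks by descent.

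Let $\cD$ be an $\Omega$-graded theory. By Lemma~\ref{lem:adjoint}, $\Ind\cD$ inherits all these hypotheses from $\Ind\Shv_c$, and $\cD(\pt)=\Vect^{\Omega,c}$. The operation $\cC\mapsto\bar\cC$ preserves limits, colimits and adjunctions, so it takes the resulting formalism to the usual one.

On schemes, all six operations and $\DD$ therefore commute with $\oblv$ and preserve $\cD$. For a stack put $\cD(\cY)=\lim_{S\to\cY}\cD(S)$. The same statement holds on stacks for $f^*$, $f^!$, $\otimes$, internal Hom and $\DD$, which are smooth-local. The functor $f_!$ also commutes with $\oblv$. Formula \eqref{eq:hom} holds in $\cD(\cY)$, since direct sums commute with totalizations of uniformly bounded below complexes. In particular, a lift of a simple perverse sheaf is unique up to $\tw a$.

\subsubsection{Smooth maps}\label{sss:smooth}
Assume (M1), and let $f$ be smooth of relative dimension $d$. Then $f^!\simeq f^*\otimes f^!\one$, and the stalks of $f^!\one$ are $\one\tw{2d}[2d]$. Indeed, this reduces to $p\colon\Aone\to\pt$. There $p^!\one\simeq\one\tw a[2]$ by uniqueness of lifts, and $p_!p^!\one\simeq\one$ gives $a=2$.

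\begin{lem}\label{lem:t}
Suppose that every simple perverse sheaf on $\cY$ lifts to $\cD(\cY)$. Then the lifts generate $\cD(\cY)$ under shifts and extensions, and the preimage of the perverse $t$-structure is a $t$-structure. If $\oblv F$ is perverse and semisimple, then $F$ is a sum of such lifts.
\end{lem}
\begin{proof}
Let $F\ne0$, and let $P$ be a simple quotient of the top perverse cohomology ${}^pH^m(\oblv F)$. By \eqref{eq:hom}, there is a nonzero map $F\to\tilde P[-m]$ for some lift $\tilde P$. It is surjective on ${}^pH^m$, so its fibre has smaller total length. By induction we get a filtration of $F$ by shifted lifts, which refines the truncation filtration of $\oblv F$. This gives the truncation triangles, and \eqref{eq:hom} gives orthogonality. For the last claim, the degree zero component of a splitting is a splitting.
\end{proof}

\subsection{Equivariant families of sheaves}\label{ss:equiv}
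For a complete Noetherian local ring $R$ with finite residue field of characteristic $\ell$, let $\Dc(X,R)=\lim_nD_{\mathrm{ctf}}(X,R/\fm^n)$. This is the category of constructible pro-\'etale complexes with perfect stalks \cite{BS,HRS}. By Deligne's finiteness theorem \cite{D1}, it is stable under direct images. For the same reason, its Hom complexes are perfect over $R$ and commute with local homomorphisms $R\to R'$. Define
\[
D(X,W)=\Dc(X,R)\otimes_{\Perf(R)}\Perf(W),\qquad
\cM(X)=\operatorname*{colim}_{(R,W)\in\mathcal W}D(X,W)^{h\Gamma_{k_0}}.
\]
Here $\Gamma_{k_0}$ acts on $R$, and on $X$ through a model over $k_0$. Since $\Sch_k=\operatorname{colim}\Sch_{k_0}$, this defines a functor from $\Sch_k^{\mathrm{op}}$ to symmetric monoidal $\Lambda$-linear categories.

Each $y\in W(\Lambda)$ gives a functor $y^*\colon D(X,W)\to\Shv_c(X)$, and the points $z$ give $z^*\colon\cM\to\Shv_c$. For $F,G\in\cM(X)$, the enriched Hom is an equivariant perfect complex. So it lies in $\cM(\pt)$, and
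\begin{equation}\label{eq:fibre}
y^*\uHom(F,G)\simeq R\Hom(y^*F,y^*G).
\end{equation}

\begin{lem}\label{lem:IC}
In Proposition~\ref{prop:family}, let $j\colon U\to X$ be a locally closed immersion. After shrinking $W$ and enlarging $k_0$, there are objects $j_!A$ and $\IC(A)$ of $D(X,W)^{h\Gamma_{k_0}}$ whose fibres at $y\in W(\Lambda)$ are $j_!A_y$ and $\IC(A_y)$, compatibly with the stabilizer of $y$.
\end{lem}
\begin{proof}
The difficulty is that $A$ need not be perfect over $R$. Call a bounded pro-\'etale complex of $R$-modules \emph{coherent} if, on the strata of some stratification, its cohomology sheaves come from continuous representations on finite $R$-modules. Let $R_0\subset R$ be a finite inclusion of a power series ring over $\cO_E$. Since $R_0$ is regular, a complex is coherent exactly when it lies in $\Dc(X,R_0)$. So coherent complexes are stable under direct images and truncations.

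Shrink $W$ so that it is covered by the principal opens $\Spec R[1/h]$ that are \'etale over some such $R_0$. This is an invariant condition, and it holds generically. On such an open set, $D(X,\Spec R[1/h])$ is the thick subcategory of pro-\'etale complexes generated by the $F[1/h]$ with $F\in\Dc(X,R)$, because localization is fully faithful \cite{HRS}. Let $G$ be coherent. Then $R\otimes^L_{R_0}G\in\Dc(X,R)$, and $G[1/h]$ is a summand of its localization by \'etaleness. By Zariski descent, the $G[1/h]$ define an object of $D(X,W)$. This construction is functorial and equivariant, and its fibre at $y$ is $G\otimes^L_{R,y}\Lambda$.

Apply it to $j_!A$, and to the complex given by Deligne's formula for $A[\dim U]$, using a stratification as in Lemma~\ref{lem:sp}. Shrink $W$ so that the cohomology stalks of the finitely many complexes in that formula are locally free on $W$. Then the fibre at $y$ commutes with the truncations. It commutes with the direct images because $W$ is regular, so that the residue field of $y$ is perfect.
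\end{proof}

\subsection{The case of a point}\label{ss:point}
An equivariant coherent sheaf on $W$ is locally free on a smaller invariant open set. An invariant function is constant by (C2). Hence $\cM(\pt)$ has a bounded $t$-structure whose heart $\cT$, the colimit of the categories of equivariant vector bundles, is Tannakian over $\Lambda$. It has the fibre functor $\omega=z^*$.

An \emph{arithmetic point} consists of $(R,W)\in\mathcal W$, a Frobenius element $\gamma\in\Gamma_{k_0}$, and a $\gamma$-fixed $y\in W(\Lambda)$. Given $(R_1,W_1)\in\mathcal W$ and a finitely generated ring $B\subset k$, consider the arithmetic points with $(R,W)\ge(R_1,W_1)$ and $B\subset V^\gamma$. These sets are nonempty by (C3) and Lemma~\ref{lem:dense}, and they form a filter base. Choose an ultrafilter containing them. Let ${}^*\Lambda$ and $\Omega$ be the corresponding ultrapowers of $\Lambda$ and of the ordered group $\mathbb R$.

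Fix $\iota\colon\Lambda\simeq\mathbb C$. For $M\in\cT$, grade $M_y$ by the weights $2\log_q|\iota\alpha|$ of the eigenvalues $\alpha$ of $\gamma$. The ultraproduct of the $M_y$ is a fibre functor $\omega^*$ on $\cT$ over ${}^*\Lambda$, graded by $\Omega$.

\begin{lem}\label{lem:descent}
There is a tensor $\Omega$-grading of $\omega$ such that $\omega(M)$ and $\omega^*(M)$ have the same graded dimension for all $M\in\cT$.
\end{lem}
\begin{proof}
Subcategories are taken to be Tannakian and closed under subquotients. Call a grading of $\omega$ on a subcategory \emph{admissible} if, on each finitely generated subcategory of it, $\omega\otimes{}^*\Lambda\simeq\omega^*$ as graded fibre functors.

Let $\cS$ be finitely generated, with algebraic group $G_\cS$. The field ${}^*\Lambda$ is algebraically closed, so the two fibre functors on $\cS$ are isomorphic over it. The grading of $\omega^*$ then gives a homomorphism to $G_{\cS,{}^*\Lambda}$ from the diagonalizable group with characters $\Omega$. Its image is a torus. After conjugation it lies in a maximal torus defined over $\Lambda$, and the homomorphism is then defined over $\Lambda$. So admissible gradings on $\cS$ exist. By the Nullstellensatz they form a single $G_\cS(\Lambda)$-orbit.

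By Zorn's lemma, take a maximal subcategory $\cS$ with an admissible grading $\chi$. Let $M\in\cT$, and let $\cS'\subset\cS$ be finitely generated. Since $G_{\langle\cS',M\rangle}\to G_{\cS'}$ is surjective, $\chi|_{\cS'}$ has admissible extensions to $\langle\cS',M\rangle$. Each is determined by its grading of $\omega(M)$, and these gradings form one orbit of an algebraic subgroup $H_{\cS'}\subset\GL(\omega(M))$. The groups and the orbits decrease as $\cS'$ grows. The groups stabilize, so the orbits do too. Hence $\chi$ extends to $\langle\cS,M\rangle$, and $\cS=\cT$.
\end{proof}

\begin{lem}\label{lem:derived}
Let $\cA$ be a small rigid symmetric monoidal stable $\Lambda$-linear category with a bounded $t$-structure. Suppose that its heart $\cT'$ is a Tannakian tensor subcategory over $\Lambda$. For any abelian group $\Omega'$, an $\Omega'$-graded fibre functor on $\cT'$ extends to an exact symmetric monoidal functor $\cA\to\Vect^{\Omega',c}$, uniquely up to equivalence.
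\end{lem}
\begin{proof}
The universal property of $D^b$ gives tensor functors $r\colon\Ind D^b(\cT')\to\Ind\cA$ and $\phi\colon\Ind D^b(\cT')\to\Vect^{\Omega'}$. The source of $r$ is rigid and its image generates. By Barr--Beck, $\Ind\cA$ is the category of modules over the commutative algebra $\mathcal B=r^R\one$. So extensions correspond to augmentations of $\phi(\mathcal B)$.

The functor $r$ is $t$-exact and is the identity on hearts. Hence $H^{<0}\phi(\mathcal B)=0$ and $H^0\phi(\mathcal B)=\Lambda$. Such an algebra has a Sullivan model \cite[\S4.1]{Lu}, which may be built from homogeneous generators. That is, it is the colimit of a sequence starting at $\Lambda$, each step being a pushout along $\operatorname{Sym}(V)\to\Lambda$ with $H^{<2}(V)=0$. The space $\operatorname{Map}(V,\Lambda)$ is simply connected. So at each step the extensions of an augmentation form a nonempty connected space, and the same holds in the limit.
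\end{proof}

We obtain $\gr\colon\cM(\pt)\to\Vect^{\Omega,c}$. By the case $\Omega'=0$, we may also fix an equivalence $\oblv\circ\,\gr\simeq z^*$.

\subsection{The construction}\label{ss:constr}
Put $\cD^\Omega(X)=\cM(X)\otimes_{\cM(\pt)}\Vect^{\Omega,c}$, and write $\gr\colon\cM\to\cD^\Omega$ for the natural functor.

\begin{prop}\label{prop:Omega}
$\cD^\Omega$ is an $\Omega$-graded sheaf theory. Let $L$ be irreducible on a smooth connected locally closed $U\subset X$ of dimension $d$. Then $\IC(L)$ has a lift $\tIC(L)$, with restriction $\tilde L[d]$ to $U$, such that:
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item the stalks of $\tilde L$ lie in degree $0$;
\item $H^i(\tIC(L)_x)$ lies in degrees $\le d+i$ for all $x\in X(k)$;
\item if $d=1$, the degrees of $H^i_c(U,\tilde L)$ are ordinary integers $\le i$, and $H^2_c(U,\tilde L)$ lies in degree $2$.
\end{enumerate}
\end{prop}
\begin{proof}
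The functor $\cM(X)\otimes_{\cM(\pt)}\Vect^c\to\Shv_c(X)$ induced by $z^*$ is fully faithful by \eqref{eq:ind} and \eqref{eq:fibre}. Its image is thick and contains each $\IC(L)^{\oplus r}$ by Lemma~\ref{lem:IC}. So it is an equivalence, which is the first claim.

Consider the lift $\gr\,\IC(A)$ of $\IC(L)^{\oplus r}$. By Lemma~\ref{lem:descent}, the degrees in its stalk at $x$ are the ultralimits of the weights of $\IC(A_y)_x$. Proposition~\ref{prop:family}(ii), Lemma~\ref{lem:sp} and (F2) therefore give (W1) and (W2) for this object.

For (W3), take $X$ to be a complete curve. Then $R\Gamma_c(U,\gr A)=\gr\,\uHom(\one,j_!A)$ by \eqref{eq:ind}. By \eqref{eq:fibre}, its degrees are the ultralimits of the weights of $R\Gamma_c(U,A_y)$. By Lemma~\ref{lem:sp} and (F3), these weights lie in a fixed finite set of integers and satisfy the stated bounds.

The graded algebra $\operatorname{End}(\IC(L)^{\oplus r})=M_r(\Lambda)$ acts faithfully on a stalk over $U$. So it lies in degree $0$, and a rank one idempotent cuts out $\tIC(L)$.
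\end{proof}

By \S\ref{sss:smooth} and uniqueness of lifts,
\begin{equation}\label{eq:dual}
\DD\,\tIC(L)\simeq\tIC(L^\vee)\tw{2d}.
\end{equation}

\subsection{Integrality of weights}\label{ss:integral}
Call $F$ \emph{integral} if every $H^i(F_x)$ is an iterated extension of objects $\one\tw n$ with $n\in\ZZ$. The wording here and in the next proof is chosen for reuse in \S\ref{s:unique}. In the heart over a point, integral objects are stable under subquotients and extensions. So integral objects form thick subcategories, stable under $f^*$ and $\otimes$.

\begin{prop}\label{prop:integral}
The integral objects of $\cD^\Omega(X)$ form the stable subcategory generated by the $\tIC(L)\tw n$ with $n\in\ZZ$. They are preserved by the six operations and by $\DD$.
\end{prop}
\begin{proof}
Let $F$ be perverse, and suppose $\IC(L)\subset\oblv F$. Then $M=H^0\uHom(\tIC(L),F)$ is nonzero, and
\begin{equation}\label{eq:socle}
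M\otimes\tIC(L)\to F
\end{equation}
is injective, as one sees after applying $\oblv$. It follows that an object $F$ with $\oblv F$ lisse on a smooth connected $U$ is an iterated extension of objects $M\otimes\tilde L[-i]$, with $M\otimes\tilde L_x$ a subquotient of $H^i(F_x)$. If $F$ is integral, so are these $M$, by (W1).

\emph{Step 1: $f_!$ preserves integrality.} By base change, excision and projections of affine space, it suffices to treat $R\Gamma_c(U,F)$ for $F$ lisse on an open $U\subset\Aone$. This follows from the filtration just described and (W3).

\emph{Step 2: if $P\ne0$ is a perverse sheaf on an affine scheme $X$, then $H^0_c(X',P)\ne0$ for some principal open $X'$.} We use induction on the dimension $e$ of the support, the case $e=0$ being clear. After shrinking $X$, we may assume that $P$ is lisse on a smooth support, on which a function $g$ cuts out a nonempty smooth divisor $Z$. By induction, after further shrinking, $H^{-1}_c(Z,P)\ne0$. Artin vanishing gives $H^{-1}_c(X,P)=0$. So $H^{-1}_c(Z,P)$ injects into $H^0_c(X_g,P)$.

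\emph{Step 3: $\tIC(L)$ is integral.} We use induction on $d=\dim U$. We may assume that $X$ is affine and that $j\colon U\to X$ is a dense affine open. There is an exact sequence of perverse objects
\[
0\to K\to F\to\tIC(L)\to0
\]
with $F$ integral and $\dim\operatorname{supp}K<d$, namely with $F=j_!\tilde L[d]$. Suppose $K\neq0$. Take $M\otimes\tIC(L')\subset K$ as in \eqref{eq:socle}. By induction $\tIC(L')$ is integral. Choose $X'$ for it by Step 2. By Artin vanishing,
\[
M\otimes H^0_c(X',\tIC(L'))\hookrightarrow H^0_c(X',F).
\]
Both cohomology groups are integral by Step 1, and the first is nonzero. So $M$ is integral. We may then divide $K$ and $F$ by $M\otimes\tIC(L')$. After finitely many such steps, $K=0$.

\emph{Step 4.} The cone of $j_!\tilde L[d]\to\tIC(L)$ is integral and has smaller support. By excision, the filtration above, and induction on the support, the $\tIC(L)\tw n$ generate all integral objects. Stability under $\DD$ follows from \eqref{eq:dual}. The remaining operations are built from $f^*$, $f_!$, $\otimes$ and $\DD$.
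\end{proof}

\begin{defn}
$\Shv_{\gr,c}(X)$ is the category of integral objects of $\cD^\Omega(X)$.
\end{defn}

\begin{thm}\label{thm:exist}
$\Shv_{\gr,c}$ is a mixed graded sheaf theory.
\end{thm}
\begin{proof}
Enriched Homs between integral objects are integral, so only $a\in\ZZ$ contribute to \eqref{eq:hom}. Every simple perverse sheaf has an integral lift. Hence $\Shv_{\gr,c}\otimes_{\Vect^{\gr,c}}\Vect^c\simeq\Shv_c$. Condition (M1) is part of (W3). The d\'evissage of Step 1 and the bound in (W3) give (M2). By (W2) and \eqref{eq:dual}, $\tIC(L)$ is pure of weight $d$, which is (M3).
\end{proof}

\section{Graded sheaves: weights and perversity}\label{s:weights}
Let $\cD$ be any mixed theory. We bound the weights of Hom complexes on stacks in \S\ref{ss:est}, and describe the pure perverse objects in \S\ref{ss:pure}. In \S\ref{ss:proof} we conclude with Bondarko's criterion, as Ho and Li do. By \S\ref{sss:smooth}, both weight conditions are local in the smooth topology.

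\subsection{Hom estimates}\label{ss:est}
The following is the analogue of a theorem of Sun \cite{Su}.

\begin{prop}\label{prop:est}
If $F\in\cD(\cY)$ has weights $\le a$, then $H^i_c(\cY,F)$ lies in degrees $\le a+i$. If also $G$ has weights $\ge b$, then $\Hom(F,G[i])=0$ for $i>a-b$.
\end{prop}
\begin{proof}
The first claim holds on schemes by (M2), and on algebraic spaces by excision. A stack with affine stabilizers is stratified by quotients of algebraic spaces by general linear groups \cite[Prop.~3.5.9]{Kr}. So we may assume that $\cY=[Z/\GL_m]$.

Let $p\colon\mathcal V\to\cY$ be the vector bundle attached to $\Hom(k^N,k^m)$. Then $R\Gamma_c(\cY,F)=R\Gamma_c(\mathcal V,p^!F)$, and $p^!F$ has weights $\le a$. The surjective maps form an algebraic space $\mathcal V^\circ$, whose complement has codimension $N-m+1$. For fixed $i$ and large $N$, we thus have $H^i_c(\mathcal V^\circ,p^!F)=H^i_c(\mathcal V,p^!F)$.

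The second claim follows from $\uHom(F,G)=R\Gamma_c(\cY,F\otimes\DD G)^\vee$.
\end{proof}

\subsection{Pure perverse objects}\label{ss:pure}
Let $\cA_n(\cY)$ consist of the objects $F$ that are pure of weight $n$ and for which $\oblv F$ is perverse and semisimple.

\begin{prop}\label{prop:pure}
The functor $\oblv$ is an equivalence from $\cA_n(\cY)$ to the category of semisimple perverse sheaves on $\cY$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:est}, a nonzero object is pure of at most one weight. Suppose that every simple perverse sheaf on $\cY$ has a pure lift. Then it has exactly one lift of weight $n$, up to isomorphism. The claim then follows from Lemma~\ref{lem:t} and \eqref{eq:hom}. By (M3), this settles the case of schemes.

Now let $P$ be simple on $\cY$. Its pullback to any scheme smooth over $\cY$ is a shift of a semisimple perverse sheaf. Indeed, intermediate extension commutes with smooth pullback, and a smooth map of finite type between smooth connected stacks has open image on fundamental groups. The equivalence for schemes is compatible with smooth pullback, up to the evident shift. So on the \v Cech nerve of an atlas, $P$ lifts together with its descent datum, and the lift is pure. Apply this first to algebraic spaces and then to stacks.
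\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof}
Take the theory of Theorem~\ref{thm:exist}. Part (i) follows from \eqref{eq:hom} and Proposition~\ref{prop:pure}. Part (ii) is \S\ref{sss:six}, except for $f_*$. We define $f_*$ as the right adjoint of the ind-extension of $f^*$. It commutes with $\oblv$ by (i) and Lemma~\ref{lem:adjoint}.

Lemma~\ref{lem:t} gives the perverse $t$-structure and shows that the semisimple abelian categories $\cA_n$ generate. By Propositions~\ref{prop:est} and~\ref{prop:pure},
\[
\Hom(\cA_a,\cA_b[i])=0\quad\text{unless}\quad 0<i\le a-b\ \text{ or }\ i=a-b=0 .
\]
Under these hypotheses, \cite[Thm.~1.2.1]{Bo} gives a bounded weight structure transversal to the $t$-structure, whose pure perverse objects of weight $n$ form $\cA_n$. Its two halves are generated under extensions and retracts by the $\cA_a[j]$ with $a+j\le0$ and with $a+j\ge0$ respectively. They are therefore contained in our classes of weights $\le0$ and $\ge0$. Our classes satisfy the orthogonality axiom by Proposition~\ref{prop:est}, so both inclusions are equalities. This proves (iii).

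In (iv), the claim for $f^*$ is clear. The claim for $f_!$ follows from base change and Proposition~\ref{prop:est}. The other two follow by duality.

For (v), parts (i) and (iii) give all the conditions except the decomposition of Ext groups in the abelian categories. For this we follow \cite[\S3.6]{HL}. The functor $\mathsf c$ takes a simple perverse sheaf $P$ to $\bigoplus_n\tilde P\tw n$. So $\oblv$ and $\mathsf c$ form an exact adjoint pair between the ind-completed hearts. These hearts are locally Noetherian. Hence, for constructible perverse $F$ and $G$,
\[
\Ext^i(\oblv F,\oblv G)=\Ext^i\Bigl(F,\bigoplus_nG\tw n\Bigr)=\bigoplus_n\Ext^i(F,G\tw n).
\]
This completes the proof. \qed

\section{Graded sheaves: uniqueness}\label{s:unique}
In \S\ref{ss:curve} we show that the axioms determine the weights at the boundary of a curve. In \S\ref{ss:two} we use this to obtain any two theories from a common refinement. The comparison with Ho and Li is in \S\ref{ss:HL}.

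\subsection{Weights at a boundary point}\label{ss:curve}
In a mixed theory, let $\tIC(L)$ be the pure lift of weight $d=\dim U$. It satisfies (W2), and by \S\ref{sss:smooth} it satisfies (W1) and \eqref{eq:dual}.

Let $j\colon U\subset\mathbb P^1$ be open and let $x\notin U$. For a local system $L$ on $U$, let $\Psi(L)$ be the unipotent part of the local monodromy at $x$, with logarithm $N$. Thus $H^{-1}(\IC(L)_x)=\ker N$.

\begin{lem}\label{lem:boundary}
For irreducible $L$ and $m\ge0$, the part of $H^{-1}(\tIC(L)_x)$ in degrees $\le-m$ is $\ker N\cap\operatorname{im}N^m$.
\end{lem}
\begin{proof}
We adapt \cite[1.8.4]{D2}. We may assume that $x=0$ and $U\subset\Gm$. The group $H^1(\Gm,\one)$ lies in degree $2$, by duality. So the Kummer extension lifts to $\one\to\mathcal K\to\one\tw{-2}$. For a graded local system $F$, Beilinson's formula \cite{Be}
\[
\Psi(\oblv F)=\operatorname*{colim}_mH^0\bigl(x^*j_*(F\otimes\operatorname{Sym}^m\mathcal K)\bigr)
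\]
puts a grading on $\Psi$. The multiplication of $\operatorname{Sym}\mathcal K$ shows that the injections $\Psi(F)\otimes\Psi(G)\to\Psi(F\otimes G)$ are graded. The operator $N$ comes from $\mathcal K\to\one\tw{-2}$, so it has degree $-2$. If the stalks of $F$ lie in degree $0$, then $\ker N$ lies in degrees $\le0$. This is (W2) for irreducible $F$, and follows in general by left exactness.

Split $\Psi(\tilde L)$ into graded Jordan blocks. Take a block $v,Nv,\dots,N^mv$, with $N^mv$ in degree $a$. The vector $\sum_i(-1)^iN^iv\otimes N^{m-i}v$ is nonzero, is killed by $N$, and has degree $2a+2m$. So $a\le-m$. The dual block of $\Psi(\tilde L^\vee)=\Psi(\tilde L)^\vee$ ends in degree $-a-2m$, so $a\ge-m$ by the same argument. Thus $a=-m$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}\label{ss:two}
Let $\cD_1,\cD_2$ be mixed theories, and put $\cN(X)=\cD_1(X)\times_{\Shv_c(X)}\cD_2(X)$. The six operations, the perverse $t$-structure, the twists $\tw n$ and the objects $\tIC(L)$ are defined componentwise. The heart of $\cN(\pt)$ consists of vector spaces with two gradings. Define the integral objects $\cN^{\mathrm{int}}\subset\cN$ as in \S\ref{ss:integral}.

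For $L$ irreducible on an open $U\subset\Aone$, the object $R\Gamma_c(U,\tilde L)\in\cN(\pt)$ is integral. Indeed, $H^i(\mathbb P^1,\tIC(L))$ lies in degree $i+1$ for both gradings, by (M2) and duality. On the boundary stalks, the two gradings define the same filtration by Lemma~\ref{lem:boundary}, so these stalks are integral too.

This is the only part of (W3) used in the proof of Proposition~\ref{prop:integral}. Its other inputs were the six operations, the $t$-structure, (W1) and \eqref{eq:dual}. So that proof applies to $\cN$. Hence the $\tIC(L)$ are integral, and so are the enriched Homs between integral objects. By \eqref{eq:ind}, the projections $\mathrm{pr}_i$ induce fully faithful functors
\[
\cN^{\mathrm{int}}(X)\otimes_{\cN^{\mathrm{int}}(\pt),\,\mathrm{pr}_i}\Vect^{\gr,c}\longrightarrow\cD_i(X),\qquad i=1,2.
\]
They are symmetric monoidal and natural in $X$, and they are equivalences by Lemma~\ref{lem:t}.

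It remains to identify $\mathrm{pr}_1$ and $\mathrm{pr}_2$ on $\cN^{\mathrm{int}}(\pt)$. The simple objects of its heart are the $\one\tw n$. So the Tannakian group is an extension of $\Gm$ by a pro-unipotent group, and the two gradings are two splittings. Levi subgroups of a pro-algebraic group in characteristic zero are conjugate \cite{HoM}. Thus the two graded fibre functors are isomorphic, and Lemma~\ref{lem:derived} gives $\mathrm{pr}_1\simeq\mathrm{pr}_2$. The resulting equivalence $\cD_1\simeq\cD_2$ matches the objects $\tIC(L)\tw n$. \qed

\subsection{Proof of Proposition~\ref{prop:compare}}\label{ss:HL}
Taking $R=\cO_E$ gives tensor functors $\Shv_{\mathsf m,c}(X_0)\to\cM(X)$, natural in the scheme $X_0$. By Lemma~\ref{lem:descent}, $\gr$ puts a pure Frobenius module of weight $n$ in degree $n$. So mixed sheaves become integral. The category $\Shv_{\mathsf m,c}(\Spec\FF_q)$ is the derived category of its heart. Hence on it $\gr$ is the functor used by Ho and Li, compatibly with the forgetful functors.

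By descent and extension of scalars, we get a $\Vect^{\gr,c}$-linear functor $\Shv^{\mathrm{HL}}_{\gr,c}(\cY)\to\Shv_{\gr,c}(\cY)$ commuting with $\oblv$. Formula \eqref{eq:hom} holds on both sides \cite[\S2.7]{HL}, so the functor is fully faithful. It preserves the weights of simple perverse objects, as one sees on their generic stalks. Its image is generated by all lifts of the simple perverse sheaves in $\Shv_{\infty,c}(\cY)$. That subcategory is closed under perverse constituents \cite[\S3.6]{HL}, so the filtration in Lemma~\ref{lem:t} finishes the proof. \qed

\appendix
\section{Finiteness of monodromy in characteristic $\ell$}\label{s:dJ}
The following statement, conjectured by de Jong \cite{dJ}, was used in Proposition~\ref{prop:family}. For $\ell>2$ it is due to Gaitsgory \cite{G2}, who redoes the construction of Hecke eigensheaves with coefficients of characteristic $\ell$. We instead specialize traces from the case of $\Lambda$-coefficients \cite{FGV,G1}, which works for every $\ell$.

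\subsection{Reduction to Whittaker sums}

\begin{thm}\label{thm:dJ}
Let $X$ be a smooth geometrically connected variety over $\FF_q$, of characteristic $p\ne\ell$. Let $\FF$ be a finite field of characteristic $\ell$. Every continuous $\rho\colon\pi_1(X)\to\GL_n(\FF[[t]])$ has finite image on the geometric fundamental group $\pi_1(\bar X)$.
\end{thm}

Put $\mathbf F=\FF((t))$. By \cite[\S2]{dJ}, we may assume that $X$ is a projective curve, that $\rho|_{\pi_1(\bar X)}$ is absolutely irreducible over $\mathbf F$, and that $n\ge2$. The genus $g$ is then at least $2$. We may also assume that $q$ is a square and that $\mu_p\subset\FF$. By \cite[\S4]{dJ}, it suffices to find a nonzero unramified $\mathbf F$-valued cusp form on $\GL_n$ with the Hecke eigenvalues of $\rho$.

Let $\varphi$ be the Shalika--Piatetski-Shapiro sum of the Whittaker function of $\rho$ \cite[\S2]{FGKV}. It is a nonzero cuspidal Hecke eigenfunction, invariant under the rational mirabolic subgroup. These facts use only Schur polynomials and Fourier analysis on groups of exponent $p$, so they hold over $\mathbf F$. We must prove invariance under all rational points of $\GL_n$.

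View $\varphi$ as a function of pairs $(M,s)$, with $M$ a vector bundle of rank $n$ and $s$ a rational point of
\[
P=\Hom(K_X^{\otimes(n-1)},M)\smallsetminus\{0\}.
\]
Since $\varphi$ has a central character, it suffices to show that $\varphi(M,s)$ is independent of $s$ after twisting $M$ by a sufficiently positive line bundle.

\subsubsection{Laumon's construction}
Let $\nu\colon Q\to P$ classify subsheaves $M^0\subset M$ of rank $n$ with a complete flag of subbundles, whose successive quotients are identified with $K_X^{\otimes(n-1)},\dots,\cO_X$. The extension classes define $\mathrm{ev}\colon Q\to\Aone$. Let $d$ be the length of $M/M^0$.

For a local system $\mathcal E$ on $\bar X$, let $\mathrm{Spr}_{\mathcal E}$ be the direct image to $Q$ of $\mathcal E^{\boxtimes d}$ from the space of complete flags in $M/M^0$. It is pulled back from the stack of torsion sheaves, where the corresponding map is small. So $\Sd$ acts on it, for any adic coefficient ring. Its invariants over $\Lambda$ form Laumon's sheaf. Put
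\[
\mathcal K_{\mathcal E}=\nu_!(\mathrm{Spr}_{\mathcal E}\otimes\mathrm{ev}^*\mathcal L_\psi),
\]
with $\mathcal L_\psi$ an Artin--Schreier sheaf. We use two results.
\begin{enumerate}[label=(\alph*)]
\item Let $M$ be sufficiently positive. For every irreducible $\Lambda$-local system $\mathcal E$ of rank $n$ on $\bar X$, the complex $\mathcal K_{\mathcal E}^{\Sd}$ is constant on $P$. This is the descent theorem of \cite[\S6]{FGV}, with its vanishing hypothesis proved in \cite{G1}. No Weil structure is needed, and the bound on $M$ does not depend on $\mathcal E$.
\item Up to a unit depending only on $d$,
\[
\varphi(M,s)=\sum_{x\in\nu^{-1}(s)(\FF_q)}\psi(\mathrm{ev}\,x)\,L_\rho(M/M^0_x).
\]
Here $L_\rho$ is the trace function of Laumon's sheaf, a universal polynomial in the coefficients of the characteristic polynomials of Frobenius elements. This is the main theorem of \cite{FGKV}. Its proof is local and allows arbitrary conjugacy classes. So it is a polynomial identity over $\ZZ[1/p,\mu_p]$, and it holds over $\mathbf F$.
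\end{enumerate}

\subsection{Traces modulo torsion}
Let $\cO$ be the ring of Witt vectors of $\FF$. Let $R^\square$ be the framed deformation ring over $\cO$ of the reduction of $\rho|_{\pi_1(\bar X)}$. Put $R=R^\square[[t]]$, with universal representation $\rho_R$ and local system $\mathcal E$. Then $\rho$ defines a surjection $\xi\colon R\to\FF[[t]]$ with $\xi(t)=t$. Let $\mathfrak p$ be its kernel.

Choose a lift $\sigma\in\pi_1(X)$ of Frobenius and a lift $u\in\GL_n(\cO[[t]])$ of $\rho(\sigma)$. The formula
\[
\Phi(\rho_R(h))=u^{-1}\rho_R(\sigma h\sigma^{-1})u
\]
defines an $\cO[[t]]$-automorphism $\Phi$ of $R$ with $\xi\Phi=\xi$. The operator $u\Phi$ is a semilinear Frobenius structure on $\mathcal E$, whose fibre at $\xi$ is $\rho$.

\begin{lem}
The rings $R_{\mathfrak p}$ and $R_{\mathfrak p}/\ell$ are regular, and $\ell\ne0$ in $R_{\mathfrak p}$.
\end{lem}
\begin{proof}
By Grothendieck's specialization theorem, $\pi_1(\bar X)$ is a quotient of the profinite completion of a surface group $\Sigma$, and each open subgroup has the same maximal pro-$\ell$ quotient as its preimage. So $R$ is a completed local ring of $\Hom(\Sigma,\GL_n)\times\Aone$ over $\cO$.

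Consider the product of commutators $\GL_n^{2g}\to\mathrm{SL}_n$. At an absolutely irreducible representation, the cokernel of its differential in $\mathfrak{gl}_n$ is $H^2(\Sigma,\mathrm{ad})$, which has dimension $1$. So the map is smooth there, and the absolutely irreducible locus is smooth over $\cO$. The lemma follows, since completion is a regular morphism.
\end{proof}

For a finite $R$-module $H$ with a $\Phi$-semilinear automorphism, we can therefore define
\[
\tau(H)=\sum_i(-1)^i\operatorname{tr}\bigl(\Phi,\Tor_i^R(H,\mathbf F)\bigr)\in\mathbf F .
\]
This is additive in exact sequences. We extend it to graded modules by alternating sums.

\begin{lem}\label{lem:torsion}
If $H_{\mathfrak p}$ is killed by a power of $\ell$, then $\tau(H)=0$. In particular, $\tau(H)$ depends only on $H[1/\ell]$ with its automorphism.
\end{lem}
\begin{proof}
We may assume that $\ell H_{\mathfrak p}=0$. Since $\Phi(\ell)=\ell$, the long exact sequence
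\[
\cdots\to\Tor_{i-1}^{R_{\mathfrak p}/\ell}(H_{\mathfrak p},\mathbf F)\to\Tor_i^{R_{\mathfrak p}}(H_{\mathfrak p},\mathbf F)\to\Tor_i^{R_{\mathfrak p}/\ell}(H_{\mathfrak p},\mathbf F)\to\cdots
\]
is $\Phi$-equivariant. It is finite by regularity, and the outer terms cancel in the alternating sum.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dJ}}
For $s\in P(\FF_q)$, put $\theta(s)=\tau\bigl(H^*(\mathcal K_{\mathcal E,s})^{\Sd}\bigr)$. Taking invariants is exact up to $\ell$-power torsion, which Lemma~\ref{lem:torsion} lets us ignore.

We first identify $\theta$. For each $j$, the complex $\mathcal H^j(\mathrm{Spr}_{\mathcal E})^{\Sd}\otimes^L_R\mathbf F$ is bounded and constructible, with Frobenius-stable lattices in its cohomology sheaves. The trace formula \cite[Rapport]{D1} gives
\[
\theta(s)=\sum_{x\in\nu^{-1}(s)(\FF_q)}\psi(\mathrm{ev}\,x)\ \tau\bigl(H^*(\mathrm{Spr}_{\mathcal E,x})^{\Sd}\bigr).
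\]
After inverting $\ell$, the last module is a sum of tensor products of Schur functors of stalks of $\mathcal E$. The multiplicity spaces come from the cohomology of Springer fibres and do not depend on $\mathcal E$. By Lemma~\ref{lem:torsion}, we may compute $\tau$ on the free lattice given by integral Schur functors and stable lattices in these spaces. The result is the universal polynomial $L_\rho(M/M^0_x)$. By (b), $\theta(s)$ equals $\varphi(M,s)$ up to a unit independent of $s$.

Now let $l\subset P$ be an affine line over $\FF_q$ through $s$, and let $C$ be the cone of $R\Gamma(\bar l,\mathcal K_{\mathcal E})\to\mathcal K_{\mathcal E,s}$. By (a), the perfect complex $C[1/\ell]^{\Sd}$ vanishes at every absolutely irreducible closed point of $\Spec R[1/\ell]$. This ring is Jacobson, so the complex vanishes on the whole absolutely irreducible locus. That locus contains every generization of $\mathfrak p$ in characteristic $0$. Hence $H^*(C)^{\Sd}_{\mathfrak p}$ is $\ell$-power torsion, and Lemma~\ref{lem:torsion} gives
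\[
\theta(s)=\tau\bigl(H^*(\bar l,\mathcal K_{\mathcal E})^{\Sd}\bigr).
\]
So $\theta$ is constant on $l(\FF_q)$. Since $\dim P\ge2$, any two rational points of $P$ are joined by a chain of such lines. Thus $\varphi(M,s)$ is independent of $s$. \qed

\end{document}
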